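\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Absolutely Continuous Bernoulli Convolutions without Square Integrable Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
For $\beta\in(1,2)$, the Bernoulli convolution $\nu_\beta$ is the law of $\sum a_i\beta^{-i}$, where the digits $a_i$ come from tossing a fair coin. We show that there are infinitely many $\beta$ for which $\nu_\beta$ is absolutely continuous but its density is not in $L^2$. The proof bounds the Garsia entropy from below by counting the $\{-1,0,1\}$ polynomials in a residue class modulo a polynomial in three variables.
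\end{abstract}

\section{Introduction}

Let $\beta\in(1,2)$ and let $a_1,a_2,\dots$ be independent and uniformly distributed on $\{0,1\}$. The Bernoulli convolution $\nu_\beta$ is the law of the limit of the sums
\[
X_N=\sum_{i=1}^N a_i\beta^{-i}.
\]
The basic problems are to decide when $\nu_\beta$ has a density and how regular that density must be, see \cite{PSS}. Erd\H{o}s \cite{Erdos} proved that $\nu_\beta$ is singular for Pisot $\beta$, and the first non-Pisot singular examples were found very recently \cite{OpenAI}. In the other direction, Garsia \cite{Garsia} gave algebraic integers for which there is a bounded density, and Solomyak \cite{Solomyak} proved that there is a density in $L^2$ for almost every $\beta$. Shmerkin \cite{Shmerkin} obtained a density in every $L^r$, $r<\infty$, outside a set of parameters of dimension zero. Cheng, Fang, Ma and Zhang \cite{CFMZ1} did the same for every rational $\beta$.

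We are concerned with the question of whether absolute continuity of $\nu_\beta$ forces the density to be in $L^2$. Kittle and Kogler \cite{KK} showed that it forces the density to be in $L^r$ for some $r>1$. Feng and Wang \cite{FengWang} found non-Pisot numbers, among them roots of polynomials $X^n-X^{n-1}-\cdots-X^k-1$, for which there is no $L^2$ density. Their argument does not say whether these measures are singular. For biased coins there are densities outside $L^2$ \cite{PeresSolomyak,CFMZ1,CFMZ2}, but there the Shannon and R\'enyi entropies of a single digit already differ. To our knowledge no example was known for the fair coin.

Our main theorem is the following.

\begin{theorem}\label{Thm1}
Let $\beta_k$ be the positive root of
\[
F_k(X)=X^{k^2}-X^{k^2-1}-\cdots-X^{k+1}-X^k-1.
\]
For all sufficiently large $k$, the measure $\nu_{\beta_k}$ is absolutely continuous and its density is not in $L^2(\R)$.
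\end{theorem}

The work lies in proving absolute continuity. The Garsia entropy is $H(\beta)=\lim_N H(X_N)/N$, where $H(X_N)$ is Shannon entropy with natural logarithms. We use the following criterion.

\begin{theorem}[{\cite[Theorem A]{CFMZ2}}]\label{Criterion}
Let $\beta\in(1,2)$ be algebraic and not a Salem number. Then $\nu_\beta$ is absolutely continuous if and only if $H(\beta)>\log\beta$.
\end{theorem}

We need only the sufficiency, which is also due to Kittle and Kogler. See \cite[Section 1.4]{CFMZ2} for their result and for concurrent work of Cohen and of Hokanson. Our second result verifies the criterion.

\begin{theorem}\label{Thm2}
For all sufficiently large $k$, the number $\beta_k$ is neither Pisot nor Salem, and
\[
H(\beta_k)\geq\log\beta_k+\frac{2-\beta_k}{300}.
\]
\end{theorem}

To prove this we must control exact overlaps of every length. As $k\to\infty$ they are governed by the polynomial
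\[
f(x,y,z)=2-x-y-z+xz=(1-x)(1-z)+(1-y).
\]
For $S\in\Z[x^{\pm1},y^{\pm1},z^{\pm1}]$, let $\cC(S)$ be the set of Laurent polynomials $c$ with coefficients in $\{-1,0,1\}$ such that $c\equiv S \pmod f$. We write $|S|$ for the sum of the absolute values of the coefficients of $S$, and put
\[
Z_t(S)=\sum_{c\in\cC(S)}t^{|c|},\qquad p=Z_{1/2}(1).
\]
Roughly speaking, $p$ is the probability that two $\beta_k$-expansions of a point which have just separated will later rejoin. One expects square integrability to fail when $p>1/2$, and absolute continuity to fail when $p>1/(2\log2)=0.7213\ldots$. It is easy to see that $p>1/2$. The core of the article is the upper bound.

\begin{theorem}\label{Thm3}
We have $p\leq0.716$.
\end{theorem}

In Section \ref{Links} we relate both properties of $\nu_{\beta_k}$ to exact overlaps and show that there is no $L^2$ density. In Section \ref{Model} we prove Theorem \ref{Thm3}, apart from the estimate of one integral, which is in the appendix. The numerical steps need only elementary arithmetic. In Section \ref{Transfer} we pass from $f$ back to $\beta_k$ and prove Theorems \ref{Thm2} and \ref{Thm1}.

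\section{Links to Exact Overlaps}\label{Links}

Throughout, $k\geq2$, $n=k^2$ and $\beta=\beta_k$, and asymptotic notation refers to $k\to\infty$. We have
\[
P(X):=(X-1)F_k(X)=X^n(X-2)+X^k-X+1.
\]
If $\phi$ is the golden mean then $F_k(\phi)<0<F_k(2)$, so $\phi<\beta<2$. Hence
\begin{equation}\label{Distance}
2-\beta=\frac{\beta^k-\beta+1}{\beta^n}\leq\phi^{k-n}.
\end{equation}
In particular $(\beta/2)^n\to1$. Writing $E=1/(\beta-1)=1+\e$, we get
\begin{equation}\label{Sizes}
\e\sim2-\beta\sim2^{k-n},\qquad \log(2/\beta)\sim 2^{k-n-1}.
\end{equation}

The first lemma is essentially due to Feng and Wang \cite{FengWang}. We give a proof since our $k$ grows with $n$.

\begin{lemma}\label{NoL2}
For large $k$, the measure $\nu_\beta$ has no density in $L^2$.
\end{lemma}

\begin{proof}
Let $X_N'$ be an independent copy of $X_N$, with digits $a_i'$, and put $u_N=\beta^N\Pb(X_N=X_N')>0$. If $\nu_\beta$ has an $L^2$ density then $X_\infty-X'_\infty$ has a bounded density. Since $X_N=X'_N$ implies $|X_\infty-X'_\infty|\leq E\beta^{-N}$, the sequence $u_N$ is then bounded.

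Consider the disjoint events that $a_1=a_1'$ and that the first $n+1$ differences $a_i-a_i'$ are the coefficients of $\pm F_k$. As $F_k$ has $n-k+2$ terms,
\[
u_N\geq\frac\beta2\,u_{N-1}+2^{k-n-1}\left(\frac\beta2\right)^{n+1}u_{N-n-1}.
\]
By (\ref{Distance}), the two coefficients sum to more than one exactly when
\[
2^k(\beta/2)^{2n+1}>\beta^k-\beta+1.
\]
The left side is $2^k-o(1)$ and the right side is less than $2^k-1/2$. So for large $k$ the sequence $u_N$ grows exponentially.
\end{proof}

For the entropy we follow differences of partial sums under the maps $d\mapsto\beta d+e$, $e\in\{-1,0,1\}$, giving $e=0$ twice the weight of $e=\pm1$. This way of counting overlaps is used in \cite{AFKP,BK}, as is the fact that a difference cannot return to zero once one of its expanding Galois conjugates is large. Let
\[
R_N(d)=\Pb\Big(d+\sum_{i=1}^N(a_i-b_i)\beta^{-i}=0\text{ for some }b\in\{0,1\}^N\Big).
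\]
These are even functions of $d$, and they increase with $N$ to a limit $R(d)\leq1$. Define
\[
Lg(d)=g(\beta d)+\tfrac12g(\beta d-1)+\tfrac12g(\beta d+1),\qquad h(d)=\max\{0,E-|d|\}.
\]
A union bound over the value of $a_1-b_1$ gives $R_N\leq LR_{N-1}$, and so $R\leq LR$.

\begin{lemma}\label{Entropy}
We have $H(\beta)\geq(1-R(1))\log2$.
\end{lemma}

\begin{proof}
Since $H(a_1,X_N)=\log2+H(X_{N-1})$, we have
\[
H(X_N)-H(X_{N-1})=\log2-H(a_1\mid X_N).
\]
The value of $X_N$ determines $a_1$ except on an event of probability $R_{N-1}(1)$. Thus $H(a_1\mid X_N)\leq R(1)\log2$.
\end{proof}

\begin{lemma}\label{Tent}
We have $Lh\leq(1+3\e)h$ and $R\leq2h$.
\end{lemma}

\begin{proof}
We may take $d\geq0$. Note that $\beta E=E+1$. If $\beta d\geq E$ then $Lh(d)=\frac12h(\beta d-1)=\frac\beta2h(d)$. If $\beta d<E$ then $h(d)>1/\beta>1/2$, and
\begin{align*}
Lh(d)&\leq(E-\beta d)+\tfrac12(\e+\beta d)+\tfrac12\e\\
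&=h(d)+(1-\tfrac\beta2)d+\e\leq h(d)+\tfrac32\e\leq(1+3\e)h(d).
\end{align*}
We prove $R_N\leq2h$ by induction, the case $N=0$ being clear. If $\beta d<E$ then $2h(d)>1$. Otherwise $R_N(d)\leq2Lh(d)\leq2h(d)$.
\end{proof}

For a word $e\in\{-1,0,1\}^m$, put $|e|=\sum|e_i|$ and $d_e=\beta^m+\sum_{i=1}^me_i\beta^{m-i}$.

\begin{proposition}\label{Words}
For any $\mathcal G\subset\{-1,0,1\}^m$,
\[
R(1)\leq\sum_{e\in\mathcal G}2^{-|e|}R(d_e)+2\Big((1+3\e)^m\e-\sum_{e\in\mathcal G}2^{-|e|}h(d_e)\Big).
\]
\end{proposition}

\begin{proof}
We have $R(1)\leq L^mR(1)=\sum_e2^{-|e|}R(d_e)$. Apply $R\leq2h$ to the terms with $e\notin\mathcal G$, and use $L^mh(1)\leq(1+3\e)^mh(1)$ and $h(1)=\e$.
\end{proof}

\section{A Counting Problem in Three Variables}\label{Model}

In this section we prove Theorem \ref{Thm3}. We bound $Z_t(2)$ at one value of $t$ just above $1/2$ and at one just below, and then interpolate. Fix
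\[
\sigma=0.491,\qquad\tau=\frac1{4\sigma},\qquad r=0.826.
\]
These satisfy $\sigma(r+r^{-1})<1$.

\subsection{The Structure of $\cC(S)$}

We call $s=(i,j,l)\in\Z^3$ a site and write $\mathbf x^s=x^iy^jz^l$. Order the sites lexicographically, with any ranking of the three coordinates. The lowest term of $f$ is then $2$, so every non-zero multiple of $f$ has an even lowest coefficient. This gives the following fact.
\begin{equation}\label{FirstDifference}
\text{\parbox{0.8\textwidth}{At the first site where two elements of $\cC(S)$ differ, one has coefficient $1$ and the other has coefficient $-1$.}}
\end{equation}
An initial segment of $c$ is the sum of its lowest $j$ terms, for some $j\geq0$. Suppose that $b$ is a proper initial segment of an element of $\cC(S)$. By (\ref{FirstDifference}), $b\notin\cC(S)$, and all elements of $\cC(S)$ which begin with $b$ have their next term at the same site $s(b)$. So the initial segments form a binary tree whose leaves are the elements of $\cC(S)$. We use a weighted form of Kraft's inequality for this tree.

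\begin{lemma}\label{Kraft}
Let $\mathcal B$ be a set of initial segments of elements of $\cC(S)$, none a proper initial segment of another. Suppose that $t>0$ and a function $g\geq0$ satisfy
\[
t\big(g(b+\mathbf x^{s(b)})+g(b-\mathbf x^{s(b)})\big)\leq g(b)
\]
for each proper initial segment $b$ of an element of $\mathcal B$. Then $\sum_{b\in\mathcal B}t^{|b|}g(b)\leq g(0)$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal B$ is finite. Replace a longest element, together with its sibling if present, by their parent. This does not decrease the sum, and after finitely many steps only the root $0$ remains.
\end{proof}

Taking $g=1$ shows that $Z_t(S)\leq1$ for $t\leq1/2$. Note also that $\cC(0)=\{0\}$, and that $Z_t(S)$ is unchanged when $S$ is multiplied by $\pm\mathbf x^s$.

The set $\cC(2)$ contains $2-f=x+y+z-xz$, and in each lexicographic order all of its elements start at the same site. Ranking each variable first in turn, we see that the elements of $\cC(2)$ are ordinary polynomials with no constant term. Similarly every element of $\cC(1)$ starts at the origin, and is either $1$ or $-1+c$ with $c\in\cC(2)$. Therefore
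\begin{equation}\label{OneTwo}
Z_t(1)=t\,(1+Z_t(2)).
\end{equation}

\subsection{A Bound above $1/2$}

Let $M(f)$ be the Mahler measure of $f$, so that $\log M(f)$ is the mean of $\log|f|$ on the unit torus. The following lemma is proved in the appendix.

\begin{lemma}\label{Mahler}
We have $\log(M(f)/2)>0.0188$.
\end{lemma}

We apply Lemma \ref{Kraft} with a function measuring how hard it is to complete an initial segment using real coefficients. The least squares problem involved is the usual one from prediction theory in several variables \cite{HL}.

\begin{proposition}\label{Above}
We have $Z_\tau(2)\leq0.93$.
\end{proposition}

\begin{proof}
In this proof $w$ denotes a Laurent polynomial with real coefficients, congruences are over $\R$, and $\|w\|$ is the $\ell^2$ norm of the coefficients. Let $\Lambda$ be the infimum of $\|w\|$ over multiples $w=fG$ with lowest coefficient $1$. Here $G$ has lowest coefficient $1/2$, so Jensen's formula in each variable gives $M(G)\geq1/2$. Thus $\|w\|\geq M(w)\geq M(f)/2$. By Lemma \ref{Mahler},
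\[
\delta:=\tfrac12(1-\Lambda^{-2})>0.0184,\qquad\text{and so}\qquad e^{-\delta}<0.982=2\sigma.
\]

For a polynomial $b$, let $N(b)$ be the infimum of $\|w\|^2$ over all $w$ which are supported strictly after the last site of $b$ and satisfy $b+w\equiv2\pmod f$. For $b=0$ we take the last site to be the origin. Then $N(c)=0$ for $c\in\cC(2)$, and $N(0)=4(\Lambda^2-1)$.

Let $b$ be a proper initial segment of an element of $\cC(2)$ and let $s=s(b)$. For $v\in\R$, let $J(v)$ be the infimum of $\|w\|^2$ over all $w$ supported on sites $\geq s$ with $w_s=v$ and $b+w\equiv2$. Such $w$ exist, and for a fixed $w_0$ they form the set
\[
w_0+\tfrac v2\mathbf x^sf+\mathcal L,
\]
where $\mathcal L$ is the space of multiples of $f$ supported strictly after $s$. Projecting onto the orthogonal complement of $\mathcal L$ in $\ell^2(\Z^3)$ shows that $J$ is a quadratic with leading coefficient $\Lambda^2$. Since $J\geq N(b)$ everywhere, there is $v_0\in\R$ with
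\[
N(b\pm\mathbf x^s)=J(\pm1)-1\geq N(b)+\Lambda^2(v_0\mp1)^2-1.
\]
Put $g=\exp(-N/(2\Lambda^2))$. Then
\[
\tau\big(g(b+\mathbf x^s)+g(b-\mathbf x^s)\big)\leq2\tau e^{-\delta}\,e^{-v_0^2/2}\cosh(v_0)\,g(b)\leq g(b).
\]
Lemma \ref{Kraft} gives $Z_\tau(2)\leq g(0)=e^{-4\delta}<0.982^4<0.93$.
\end{proof}

\subsection{A Bound below $1/2$}

Write $Z=Z_\sigma$, and put
\[
A=Z(2)\leq 1,\qquad\kappa=\max\{0.72,\ \sigma(1+A)/r\}.
\]
For $S=\sum_ix^iS_i(y,z)$ we call the integers $S_i(1,1)$ the charges of $S$. Since $f(x,1,1)=0$, congruent polynomials have the same charges.

\begin{lemma}\label{Charges}
Let $S=\sum_{i\leq N}x^iS_i(y,z)$ have charges $\mu_i$, with $\mu_N\neq0$. Then
\[
Z(S)\leq\kappa\,r^{\sum_i|\mu_i|}.
\]
\end{lemma}

\begin{proof}
We rank the $x$ coordinate first.

Step 1: For any $S$ and any integer $I$, let $\mathcal B_I$ be the set of truncations of elements of $\cC(S)$ to $x$-degree less than $I$. By (\ref{FirstDifference}), no element of $\mathcal B_I$ is a proper initial segment of another. Put $g(b)=\prod_{i<I}r^{|\mu_i-b_i(1,1)|}$, which equals $1$ on $\mathcal B_I$. Adding a term changes one charge by $\pm1$, and $2\sigma r\leq\sigma(r+r^{-1})\leq1$. So Lemma \ref{Kraft} gives
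\begin{equation}\label{Truncations}
\sum_{b\in\mathcal B_I}\sigma^{|b|}\leq r^{\sum_{i<I}|\mu_i|}.
\end{equation}
If these charges all vanish and $0\notin\mathcal B_I$, we can redefine $g(0)=2\sigma r$, and the bound improves to $2\sigma r$.

Step 2: Let $S=S(y,z)\neq0$ have charge $\mu$. Let $c\in\cC(S)$ and write $S-c=fG$. The lowest coefficient of $S-c$ is even, so neither $c$ nor $G$ involves negative powers of $x$. Their parts of $x$-degree zero satisfy
\[
S-c_0=(2-y-z)G_0,\qquad c-c_0\equiv x(1-z)G_0.
\]
Hence
\begin{equation}\label{OnePlane}
Z(S)\leq\sum_{c_0\in\mathcal B_1}\sigma^{|c_0|}Z((1-z)G_0).
\end{equation}
Let $Q\leq1$ be the supremum of $Z(S)$ over non-zero $S(y,z)$ of charge zero. In (\ref{OnePlane}) the last factor is $1$ if $c_0=S$ and at most $Q$ otherwise. So
\begin{equation}\label{QBound}
Z(S)\leq(1-Q)\sigma^{|S|}+Q\sum_{c_0\in\mathcal B_1}\sigma^{|c_0|}.
\end{equation}

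Suppose that $\mu=0$. If $0\in\mathcal B_1$ then $\mathcal B_1=\{0\}$, and (\ref{OnePlane}) lets us replace $S$ by $(1-z)S/(2-y-z)$. This can happen only finitely many times, so in bounding $Q$ we may assume that $0\notin\mathcal B_1$. As $|S|\geq2$, we get $Q\leq(1-Q)\sigma^2+2\sigma rQ$, that is
\[
Q\leq\frac{\sigma^2}{1-2\sigma r+\sigma^2}<0.561.
\]

Now suppose that $\mu\neq0$. If $|S|=1$ then $Z(S)=\sigma(1+A)\leq\kappa r$ by (\ref{OneTwo}). Otherwise $|S|\geq\max\{2,|\mu|\}$, so $\sigma^{|S|}\leq(\sigma/r)^2r^{|\mu|}$. As $(\sigma/r)^2<0.354$, inequalities (\ref{Truncations}) and (\ref{QBound}) give
\[
Z(S)\leq(0.439\cdot0.354+0.561)\,r^{|\mu|}\leq0.72\,r^{|\mu|}.
\]
In both cases $Z(S)\leq\kappa r^{|\mu|}$.

Step 3: Let $S$ be as in the statement and let $b\in\mathcal B_N$. Choose $c\in\cC(S)$ with truncation $b$, write $S-c=fG$, and let $G'$ be the part of $G$ of $x$-degree less than $N$. Then $S-b-fG'=x^NS'(y,z)$, where $S'$ has charge $\mu_N$. Every element of $\cC(S)$ with truncation $b$ lies in $b+\cC(x^NS')$. The lemma follows from Step 2 and (\ref{Truncations}).
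\end{proof}

For elements of $\cC(2)$ we can describe the part not involving $z$ exactly. We call $y^j(1+y+\cdots+y^{\ell-1})$ a block of length $\ell$.

\begin{lemma}\label{Blocks}
Let $c\in\cC(2)$ and $2-c=fG$. Write $G(x,y,0)=\sum x^ig_i(y)$ and $c(x,y,0)=\sum x^ic_i(y)$. Then $g_0$ is a block starting at $y^0$, of length $|c_0|$. If $i\geq1$ and $g_{i-1}=0$ then $g_i=c_i=0$. If $g_{i-1}$ is a block of length $\ell$ then one of the following holds.
\begin{enumerate}
\item $g_i=0$ and $|c_i|=\ell$.
\item $g_i$ is the block obtained from $g_{i-1}$ by removing its $a$ lowest terms and adding $b$ terms at the top, where $0\leq a<\ell$ and $b\geq0$, and $|c_i|=a+b+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $G$ is an ordinary polynomial with constant term $1$. For $(i,j)\neq(0,0)$ the coefficients of $x^iy^j$ satisfy
\[
2G_{i,j}=G_{i-1,j}+G_{i,j-1}-c_{i,j}.
\]
By induction $G_{i,j}\in\{0,1\}$. If $G_{i-1,j}=G_{i,j-1}$ then $G_{i,j}$ takes their common value and $c_{i,j}=0$. Otherwise $c_{i,j}=\pm1$. Reading this rule in order of increasing $j$ gives the lemma.
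\end{proof}

Consider the sequences $g_0,\dots,g_N$ which follow rules 1 and 2, start from a given block of length $\ell$, and stop at the first zero term $g_N$. If the lengths are $\ell=\ell_0,\ell_1,\dots,\ell_N=0$, give the sequence weight
\[
\prod_{i=1}^N\sigma^{|c_i|}r^{|\ell_i-\ell_{i-1}|}.
\]
Let $\psi(\ell)$ be the total weight. Put $q=\sigma r=0.405566$, so that the sequence with $N=1$ has weight $q^\ell$.

\begin{lemma}\label{Psi}
We have $\psi(\ell)\leq0.96\rho^\ell$, where $\rho=0.632$.
\end{lemma}

\begin{proof}
In a step from length $\ell$ to length $\ell'\geq1$ we have $a+b=|\ell-\ell'|+2j$ with $0\leq j<\min\{\ell,\ell'\}$. These steps have total weight
\[
K(\ell,\ell')=\frac{\sigma^2}{1-\sigma^2}\,q^{|\ell-\ell'|}\big(1-\sigma^{2\min\{\ell,\ell'\}}\big)\leq\frac{\sigma^2}{1-\sigma^2}\big(q^{|\ell-\ell'|}-\sigma^2q^{\ell+\ell'-2}\big),
\]
where we used $q\leq\sigma$. Summing geometric series gives
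\[
\sum_{\ell'\geq1}K(\ell,\ell')\rho^{\ell'}\leq\alpha_1\rho^\ell-\alpha_2q^\ell,
\]
where
\begin{align*}
\alpha_1&=\frac{\sigma^2}{1-\sigma^2}\cdot\frac{1-q^2}{(1-q\rho)(1-q/\rho)}=0.996\ldots,\\
\alpha_2&=\frac{\sigma^2}{1-\sigma^2}\left(\frac1{1-q/\rho}+\frac{\sigma^2\rho}{q(1-q\rho)}\right)=1.047\ldots.
\end{align*}
As $\alpha_1<1<0.96\alpha_2$, we have $q^\ell+\sum_{\ell'}K(\ell,\ell')\,0.96\rho^{\ell'}\leq0.96\rho^\ell$. The lemma follows by induction on the greatest allowed value of $N$.
\end{proof}

\begin{proposition}\label{Below}
We have $A=Z_\sigma(2)\leq0.224$.
\end{proposition}

\begin{proof}
Let $c$, $G$ and $g_0,\dots,g_N$ be as above. The sequence $(g_i)$ determines $c(x,y,0)$, and
\[
c-c(x,y,0)\equiv S:=z(1-x)G(x,y,0).
\]
The charges of $S$ are $\ell_0,\ell_1-\ell_0,\dots,\ell_N-\ell_{N-1}$, and the last of these is non-zero.

Let $A_1$ be the contribution to $A$ of those $c$ for which $G(x,y,0)$ involves $x$, that is $N\geq2$. By Lemma \ref{Charges},
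\[
A_1\leq\kappa\sum_{\ell\geq1}\sigma^\ell r^\ell\,(\psi(\ell)-q^\ell).
\]
Since $f$ is symmetric in $x$ and $z$, the remainder $A-A_1$ equals the contribution of those $c$ for which $G(0,y,z)$ does not involve $z$. Such $c$ have $c(0,y,z)=c_0+zg_0$. So $c$ is the sum of three polynomials with disjoint supports, namely $c(x,y,0)$, $zg_0$ and an element of $\cC(S-zg_0)$. The charges of $S-zg_0$ are those of $S$ with the first replaced by zero. Lemma \ref{Charges} now gives
\[
A-A_1\leq\kappa\sum_{\ell\geq1}\sigma^{2\ell}\psi(\ell).
\]
Adding these and using Lemma \ref{Psi},
\begin{align*}
\frac A\kappa&\leq0.96\left(\frac{q\rho}{1-q\rho}+\frac{\sigma^2\rho}{1-\sigma^2\rho}\right)-\frac{q^2}{1-q^2}\\
&\leq0.96\,(0.3447+0.1798)-0.1968<0.307.
\end{align*}
If $\kappa=0.72$ then $A<0.222$. Otherwise $A\leq0.1825(1+A)$, and so $A<0.224$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
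The set $\cC(2)$ contains $2-f$, which has four terms. It also contains
\[
2-(1+x)f=-x+x^2+y+xy+z-x^2z
\]
and $2-(1+z)f$, which have six terms each. We apply the Cauchy--Schwarz inequality to all the other elements, using $\sigma\tau=1/4$. Since $\sigma^4+2\sigma^6>0.086$ and $\tau^4+2\tau^6>0.102$, Propositions \ref{Above} and \ref{Below} give
\[
Z_{1/2}(2)\leq\frac3{32}+\sqrt{(0.224-0.086)(0.93-0.102)}<0.432.
\]
By (\ref{OneTwo}), $p=(1+Z_{1/2}(2))/2\leq0.716$.
\end{proof}

\section{The Garsia Entropy of $\beta_k$}\label{Transfer}

The link between $f$ and $\beta_k$ is the substitution
\[
\pi:\ x\mapsto X,\quad y\mapsto X^{k-n},\quad z\mapsto X^{-n},
\]
for which $\pi f=-X^{-n}P(X)$. In subsection \ref{Random} we construct a random power series which lies in $\cC(1)$ with probability at most $p$. We show that it otherwise differs from $1$ at some zero of $f$. In subsection \ref{Conjugates} we approximate such zeros using Galois conjugates of $\beta_k$. In subsection \ref{Finish} we use the series to choose the words in Proposition \ref{Words}.

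\subsection{A Random Power Series}\label{Random}

The generation of a site $(i,j,l)$ is $j+l$. Order the sites of $\Z_{\geq0}^3$ by generation, then by $i$, then by $j$. We define random series $c$ and $G$ supported on these sites, one coefficient at a time. At the site $s$, let $v_s$ be the coefficient of $\mathbf x^s$ in
\[
1+(x+y+z-xz)G,
\]
which depends only on earlier sites. If $v_s$ is even, put $c_s=0$. If $v_s$ is odd, call $s$ active and let $c_s=\pm1$ be a new independent fair sign. In both cases put $G_s=(v_s-c_s)/2$. Then $1-c=fG$.

Let $G^{(t)}$ be the part of $G$ in generation $t$, and let $c^{\leq t}$ and $G^{\leq t}$ be the parts of $c$ and $G$ in generations at most $t$. We have
\begin{equation}\label{Remainder}
1-c^{\leq t}=fG^{\leq t}+(y+z-xz)G^{(t)}.
\end{equation}

\begin{lemma}\label{Growth}
The coefficients of $G^{(t)}$ have modulus at most $4^t$. Almost surely, $c^{\leq t}$ and $G^{\leq t}$ are polynomials for all $t$, and their $x$-degrees are $O(t^2)$ as $t\to\infty$.
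\end{lemma}

\begin{proof}
In generation $0$ the coefficients of $G$ are $0$ or $1$. In generation $t\geq1$ we have inductively $2|G_{i,j,l}|\leq|G_{i-1,j,l}|+3\cdot4^{t-1}+1$, which gives the first claim.

Let $D_t\geq0$ be the $x$-degree of $G^{\leq t}$, taken to be $0$ if $G^{\leq t}=0$. Consider one of the $t+1$ lines parallel to the $x$-axis in generation $t$. For $i>D_{t-1}+1$, or for $i>0$ if $t=0$, each coefficient of $G$ on this line is half the previous one, rounded at random. After $2t$ steps its modulus is at most $1$. From then on it becomes zero with probability $1/2$ at each step, and stays zero. So each $D_t$ is almost surely finite, and
\[
\Pb(D_t>D_{t-1}+3t+1)\leq(t+1)2^{-t}.
\]
The Borel--Cantelli lemma gives $D_t=O(t^2)$. By (\ref{Remainder}), $c^{\leq t}$ has $x$-degree at most $D_t+1$.
\end{proof}

Let
\[
\Omega=\{(\zeta,u):|\zeta|=|u|=1,\ |u+1-\zeta|>|2-\zeta|\},\qquad\omega=\frac{2-\zeta}{u+1-\zeta}.
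\]
This is an open subset of the two dimensional torus, and it contains $(e^{\pi i/3},e^{-\pi i/3})$. On $\Omega$ we have $0<|\omega|<1$ and $f(\zeta,u\omega,\omega)=0$. Define
\[
Y(\zeta,u)=1-c(\zeta,u\omega,\omega)=1-\sum_{s=(i,j,l)}c_s\,\zeta^iu^j\omega^{j+l}.
\]
By Lemma \ref{Growth}, almost surely this series converges absolutely and locally uniformly on $\Omega$. Let $\mathcal N$ be the event that $Y$ vanishes identically on $\Omega$.

\begin{proposition}\label{Null}
We have $\Pb(\mathcal N)\leq p$.
\end{proposition}

\begin{proof}
Suppose that $\mathcal N$ occurs and that there are finitely many active sites, so that $c=c^{\leq t}$ for some $t$. By (\ref{Remainder}), the polynomial $G^{(t)}(\zeta,u,1)$ vanishes on $\Omega$. Hence $G^{(t)}=0$ and $c\in\cC(1)$. A given polynomial $b$ is the value of $c$ with probability at most $2^{-|b|}$, so this case has probability at most $p$.

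It remains to show that almost surely on $\mathcal N$ there are finitely many active sites. Each generation has finitely many, so we can list them in order as $s_1,s_2,\dots$. Let $\mathcal F_m$ be generated by the first $m$ signs. These signs determine whether $s_{m+1}$ exists and where it is.

Fix a compact $\Omega'\subset\Omega$ of Haar measure $\eta>0$, and $\theta<1$ with $|\omega|\leq\theta$ on $\Omega'$. Condition on $\mathcal F_m$, and suppose that $s=s_{m+1}$ exists and has generation $t$. For a site $s'$, let $w(s')$ be the real part of the mean over $\Omega'$ of $\mathbf x^{s'-s}$, evaluated at $(\zeta,u\omega,\omega)$. Then $w(s)=1$. By Bessel's inequality, the sum of $w(s')^2$ over generation $t'\geq t$ is at most $\theta^{2(t'-t)}/\eta$. So
\[
\sum_{s'>s}w(s')^2\leq V:=\frac1{\eta(1-\theta^2)}.
\]
Thus $\Sigma=\sum_{i>m+1}c_{s_i}w(s_i)$ is the limit of an $L^2$-bounded martingale. Given $\mathcal F_{m+1}$, it has mean zero and variance at most $V$.

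On $\mathcal N$, integrating $\mathbf x^{-s}Y$ over $\Omega'$ shows that
\[
c_s+\Sigma=w(0)-\sum_{i\leq m}c_{s_i}w(s_i),
\]
and the right side is $\mathcal F_m$-measurable. For at least one of the two values of $c_s$, this requires $\Sigma$ to take a specified value of modulus at least $1$. By Cantelli's inequality that has probability at most $V/(1+V)$. Therefore
\[
\Pb(\mathcal N\mid\mathcal F_m)\leq1-\frac1{2(1+V)}
\]
whenever $s_{m+1}$ exists. But by L\'evy's zero-one law, $\Pb(\mathcal N\mid\mathcal F_m)\to1$ almost surely on $\mathcal N$.
\end{proof}

\subsection{The Galois Conjugates of $\beta_k$}\label{Conjugates}

We need to know that certain roots of $P$ are conjugates of $\beta$. For this we use the method of Ljunggren \cite{Ljunggren}.

\begin{lemma}\label{Irreducible}
For large $k$, if $P(\gamma)=0$ and $P(1/\gamma)\neq0$ then $\gamma$ is a Galois conjugate of $\beta$.
\end{lemma}

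\begin{proof}
Write $P=P_1P_2$, where $P_1$ is the minimal polynomial of $\beta$, and put $W(X)=P_1(X)X^{\deg P_2}P_2(1/X)$. It is enough to show that $W=\pm P$, since the roots of $P_2$ are then closed under inversion. The integer polynomial $W$ has degree $n+1$, with $W(0)\neq0$, $W(\beta)=0$ and
\begin{equation}\label{Homometric}
W(X)W(1/X)=P(X)P(1/X).
\end{equation}
Comparing constant terms, the squares of the coefficients of $W$ sum to $8$.

Suppose that $W\neq\pm P$ for infinitely many $k$. Along a subsequence,
\[
W=\sum_{i=1}^IX^{e_i}U_i(X),\qquad e_i-e_{i+1}\to\infty,\qquad e_I=0,
\]
where $I\geq2$ and the $U_i$ are fixed integer polynomials with $U_i(0)\neq0$. As $\beta\to2$, we have $U_1(2)=0$. If $U_i(2)=0$ then $U_i(0)$ is even, so the squares of the coefficients of $U_i$ sum to at least $5$. If the root were multiple then $4$ would divide $U_i(0)$. Hence $2$ is a simple root of $U_1$ and $U_2(2)\neq0$.

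The equation $W(\beta)=0$ now gives $2-\beta\asymp\beta^{e_2-e_1}$. Since $e_1=n+O(1)$, equation (\ref{Distance}) gives $e_2=k+O(1)$. Put $U=W-X^{e_1}U_1$. The terms of degree greater than $n/2$ in (\ref{Homometric}) give
\[
X^{e_1}U_1(X)U(1/X)=X^n(X-2)(X^{-k}-X^{-1}+1).
\]
The terms of degree $n-k+O(1)$ here give $X^{e_1-e_2}U_1(X)U_2(1/X)=X^{n-k}(X-2)$, so $U_1=\pm(X-2)$. Then $e_1=n$ and $U=\pm(X^k-X+1)$, with the same sign. So $W=\pm P$, a contradiction.
\end{proof}

\begin{lemma}\label{Roots}
Let $(\zeta,u)\in\Omega$. For all large $k$ there is a Galois conjugate $\gamma_k$ of $\beta_k$ such that
\[
\gamma_k\to\zeta,\qquad\gamma_k^k\to u,\qquad\gamma_k^{-n}\to\omega,\qquad n(|\gamma_k|-1)\to\log(1/|\omega|)>0.
\]
\end{lemma}

\begin{proof}
Choose $\zeta_k\to\zeta$ with $\zeta_k^k=u$, and write $\zeta_k^{-n}=e^{i\varphi_k}$ with $0\leq\varphi_k<2\pi$. For $w\in\mathbb C$ put $X=\zeta_k\exp((w+i\varphi_k)/n)$. Then $X^{-n}=e^{-w}$. Also $X\to\zeta$ and $X^k\to u$ locally uniformly in $w$, so
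\[
X^{-n}P(X)\to\zeta-2+e^{-w}(u+1-\zeta).
\]
The limit vanishes where $e^{-w}=\omega$. Hurwitz's theorem gives roots $\gamma_k$ of $P$ with the four stated limits. Moreover
\[
P(1/\overline{\gamma_k})\to\overline\omega\,(\zeta-2)+u+1-\zeta\neq0.
\]
As $P$ is real, Lemma \ref{Irreducible} applies.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{Finish}

\begin{proof}[Proof of Theorem \ref{Thm2}]
By Lemma \ref{Roots}, for large $k$ the number $\beta_k$ has a conjugate other than itself outside the closed unit disc. So it is neither Pisot nor Salem.

Let $T=\lceil(\log k)^2\rceil$ and $m=(T+1)n$. Let $\Gamma_k$ be the event that $c^{\leq T}$ and $G^{\leq T}$ have $x$-degree less than $k$. This event depends only on $c^{\leq T}$, and by Lemma \ref{Growth} it almost surely occurs for all large $k$.

Now $\pi\mathbf x^{(i,j,l)}=X^{i+jk-(j+l)n}$. For large $k$, the sites with $0\leq i<k$ and generation at most $T$ therefore give distinct exponents, all in $[-Tn,k)$. So on $\Gamma_k$ we can write
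\[
C(X):=F_k(X)+1-\pi c^{\leq T}(X)=X^n+\sum_{i=1}^me_iX^{n-i}
\]
with $e\in\{-1,0,1\}^m$. The word $e$ determines $c^{\leq T}$, and $|e|=n-k+|c^{\leq T}|$. Let $\mathcal G$ be the set of words which arise in this way. Each possible value $b$ of $c^{\leq T}$ has probability $2^{-|b|}$, so for any function $g$,
\begin{equation}\label{Expectation}
\sum_{e\in\mathcal G}2^{-|e|}g(d_e)=2^{k-n}\,\mathbb E\big[g(d_e);\Gamma_k\big].
\end{equation}

We first take $g=h$. We have $d_e=\beta^{Tn}C(\beta)$, and both $F_k$ and $\pi f$ vanish at $\beta$. So (\ref{Remainder}) and Lemma \ref{Growth} give
\[
|d_e|\leq3k(T+1)4^T\beta^{(T+2)k-n}\to0,
\]
uniformly on $\Gamma_k$. Hence $\mathbb E[h(d_e);\Gamma_k]\to1$.

Next we take $g=R$. Suppose that $\Gamma_k$ occurs and $R(d_e)>0$. Then we can add finitely many terms $\pm X^i$ to $C$, with distinct $i<-Tn$, to get a Laurent polynomial vanishing at $\beta$. It vanishes at every conjugate $\gamma$ of $\beta$ as well. If $|\gamma|>1$, it follows that
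\begin{equation}\label{Trapped}
|1-\pi c^{\leq T}(\gamma)|=|C(\gamma)|\leq\frac{|\gamma|^{-Tn}}{|\gamma|-1}.
\end{equation}
Fix a sample outside $\mathcal N$ for which the conclusion of Lemma \ref{Growth} holds. Choose $(\zeta,u)\in\Omega$ with $Y(\zeta,u)\neq0$, and take $\gamma=\gamma_k$ from Lemma \ref{Roots}. Fix $\theta$ with $|\omega|<\theta<1$. The right side of (\ref{Trapped}) is $O(n\theta^T)$, which tends to zero. On the left, $\pi\mathbf x^{(i,j,l)}(\gamma_k)\to\zeta^iu^j\omega^{j+l}$ for each site. Generation $t$ contributes $O((t+1)^3)$ terms, each of modulus at most $2\theta^t$ when $k$ is large. By dominated convergence the left side tends to $|Y(\zeta,u)|>0$.

So almost surely outside $\mathcal N$ we have $R(d_e)=0$ for all large $k$. Since $R\leq1$, Fatou's lemma and Proposition \ref{Null} give
\[
\limsup_{k\to\infty}\mathbb E\big[R(d_e);\Gamma_k\big]\leq p.
\]

By (\ref{Sizes}) we have $(1+3\e)^m\e\sim2^{k-n}$. Proposition \ref{Words} and (\ref{Expectation}) now give $R(1)\leq(p+o(1))2^{k-n}$. By Lemma \ref{Entropy} and (\ref{Sizes}),
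\[
H(\beta)-\log\beta\geq\log(2/\beta)-R(1)\log2\geq\left(\tfrac12-p\log2-o(1)\right)(2-\beta).
\]
Finally, Theorem \ref{Thm3} gives $\frac12-p\log2>0.0037>1/300$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
For large $k$, Theorems \ref{Thm2} and \ref{Criterion} show that $\nu_{\beta_k}$ is absolutely continuous. By Lemma \ref{NoL2} its density is not in $L^2$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{Mahler}.

\begin{proof}
We have $f=(2-x-y)-z(1-x)$ and $M(2-x-y)=2$. By Jensen's formula in $z$, $\log(M(f)/2)$ is the mean over $|x|=|y|=1$ of
\[
\log^+\frac{|1-x|}{|2-x-y|}.
\]
By symmetry we may take $x=e^{i\theta}$ with $0<\theta<\pi$. Put $a=|1-x|=2\sin(\theta/2)$ and $b=|2-x|=\sqrt{1+2a^2}$. Define $\chi\in(0,\pi/2)$ and $t$ by $t=\cos\chi=(b-1)/a$. If $\varphi$ is the angle between $y$ and $2-x$, then
\[
|2-x-y|^2=(b-1)^2+4b\sin^2(\varphi/2)\leq a^2t^2+b\varphi^2.
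\]
Substituting $\varphi=av/\sqrt b$, the mean over $y$ is at least
\[
\frac a{2\pi\sqrt b}\int_0^{\sin\chi}-\log(t^2+v^2)\,dv=\frac a{\pi\sqrt b}\,(\sin\chi-\chi\cos\chi).
\]
We change variable from $\theta$ to $\chi$, using
\[
a=\frac{2t}{2-t^2},\qquad b=\frac{2+t^2}{2-t^2},\qquad\left|\frac{d\theta}{d\chi}\right|=\frac{2(2+t^2)}{(2-t^2)\sqrt{4-t^2}}.
\]
This gives
\[
\log\frac{M(f)}2\geq\frac1{\pi^2}\int_0^{\pi/2}t\,(\sin\chi-\chi\cos\chi)\,w(t)\,d\chi,
\]
where
\[
w(t)=\frac{(1+t^2/2)^{1/2}}{(1-t^2/2)^{3/2}(1-t^2/4)^{1/2}}\geq e^{9t^2/8}\geq1+\frac98t^2+\frac58t^4.
\]
The first inequality uses $\frac{1+v}{1-v}\geq e^{2v}$ and $\frac1{1-v}\geq e^v$ for $0\leq v<1$.

The integrals $I_j=\int_0^{\pi/2}\chi\cos^j\chi\,d\chi$ satisfy $I_0=\pi^2/8$ and $I_j=\frac{j-1}jI_{j-2}-\frac1{j^2}$. So the integrals of $t$, $t^3$ and $t^5$ against $\sin\chi-\chi\cos\chi$ are
\[
\frac34-\frac{\pi^2}{16}>0.1331,\qquad\frac12-\frac{3\pi^2}{64}>0.0373,\qquad\frac{29}{72}-\frac{5\pi^2}{128}>0.0172.
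\]
Hence $\log(M(f)/2)>0.1858/\pi^2>0.0188$.
\end{proof}

\section{Further Questions}

{\bf Question 1:} Our use of the zero-one law gives no value for the least $k$ in Theorem \ref{Thm1}. What is the least degree of an algebraic $\beta$ for which $\nu_\beta$ has a density outside $L^2$?

{\bf Question 2:} By \cite{KK}, each absolutely continuous $\nu_\beta$ has a density in $L^r$ for some $r>1$. Is there one $r>1$ which works for all such $\beta$? Theorem \ref{Thm1} shows that it would have to be less than $2$.

{\bf Question 3:} Is the Bernoulli convolution associated with $X^n-X^{n-1}-\cdots-X^3-1$ absolutely continuous for large $n$? The limiting problem then has only two variables, and the charges of Section \ref{Model} are no longer available.

\end{document}
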